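\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\CAP}{Cap}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{Short paths and energy barriers in spherical $p$-spin models}
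\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the superlevel sets of spherical $p$-spin Hamiltonians contain no mazes. With high probability, any two configurations which are connected above some energy, by a path of arbitrary length, are also connected by a path of length $O(\sqrt N)$ once the energy per site is lowered by $\epsilon$. Consequently, energy barriers are determined by the ground state energies of finitely many constrained replicas. For even models they converge, and the limit is given by a variational formula.
\end{abstract}

\maketitle

\section{Introduction}

Fix a mixture $\nu(t)=\sum_{k=2}^{p}\gamma_k^2t^k$ with $\nu(1)=1$. The spherical Hamiltonian $H_N$ is the centered Gaussian polynomial on $\R^N$ with covariance $N\nu(\sigma\cdot\sigma'/N)$, considered on the sphere of radius $\sqrt N$. The pure $p$-spin model corresponds to $\nu(t)=t^p$. We will work on the unit sphere, with the energy per site
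\[
H(x):=\frac1N H_N(\sqrt N x),\qquad \E H(x)H(y)=\frac1N\nu(x\cdot y).
\]

The height of this landscape is well understood. The ground state energy $E_\star=\lim_N\E\max H$ is given by the Parisi formula, and for the pure models Subag \cite{SubagPure} computed it, together with the free energy, directly from the generalized Thouless-Anderson-Palmer (TAP) representation. Much less is known about how the peaks are joined. The basic quantity is the height of the best pass between two configurations,
\[
M(x,y):=\sup_{\pi}\min_{t\in[0,1]}H(\pi(t)),
\]
where the supremum is over continuous paths on the sphere from $x$ to $y$. It determines the connected components of all superlevel sets, and $H(x)-M(x,y)$ is the energy barrier which must be crossed in order to move from $x$ to $y$.

A path of bounded length is described, up to a small error, by finitely many replicas with prescribed overlaps, and is therefore within reach of equilibrium methods. The definition of $M$, however, puts no bound on the length. The general bounds on the intrinsic diameter of a real algebraic set are exponential in the dimension (see e.g.\ \cite{DK}). A priori, a path which visits exponentially many states might stay strictly higher than every short path, and then no computation with finitely many replicas would detect the true barrier.

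We show that this does not happen. Let $M_L(x,y)$ be defined as $M(x,y)$, using only paths of length at most $L$. (In the original scaling their length is at most $L\sqrt N$.)

\begin{thm}[Short paths]\label{thm:short}
For any mixture $\nu$ and $\epsilon>0$ there are $L,c>0$ such that for large $N$, with probability at least $1-e^{-cN}$,
\[
M_L(x,y)\geq M(x,y)-\epsilon\qquad\text{for all unit vectors }x,y.
\]
\end{thm}

For $\Delta\geq0$ and $\rho\in(-1,1)$, define
\[
B_N(\Delta,\rho):=\max_{x\cdot y=\rho}\min\big\{M(x,y),\,H(x)-\Delta,\,H(y)-\Delta\big\}.
\]
Thus $B_N(0,\rho)$ is the highest level at which a component of the superlevel set contains two points with overlap $\rho$. Also, $B_N(\Delta,\rho)\approx E_\star-\Delta$ exactly when some two near-ground states with overlap $\rho$ are separated by a barrier of at most about $\Delta$.

Let $\mathcal Q_{k,\delta}$ be the set of Gram matrices of unit vectors $x_0,\ldots,x_k$ with $|x_i-x_{i-1}|\leq\delta$ and $x_0\cdot x_k=\rho$. For such a matrix $Q$ and a probability vector $w=(w_0,\ldots,w_k)$, put
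\[
\Phi_N(Q,w):=\E\max\Big\{\sum_{i=0}^kw_iH(x_i):\ (x_i\cdot x_j)_{i,j}=Q\Big\}.
\]

\begin{thm}[Energy barriers]\label{thm:barrier}
For any $\nu$, $\Delta$, $\rho$ and $\epsilon>0$ there are $k,\delta$ such that, with probability tending to one,
\begin{equation}\label{eq:finiteN}
\Big|B_N(\Delta,\rho)-\sup_{Q\in\mathcal Q_{k,\delta}}\min_w\big\{\Phi_N(Q,w)-\Delta(w_0+w_k)\big\}\Big|\leq\epsilon.
\end{equation}
If $\nu$ is even, then $\Phi=\lim_N\Phi_N$ exists and, almost surely,
\begin{equation}\label{eq:limit}
\lim_{N\to\infty}B_N(\Delta,\rho)=\lim_{\delta\to0}\,\sup_{k\geq1}\sup_{Q\in\mathcal Q_{k,\delta}}\min_w\big\{\Phi(Q,w)-\Delta(w_0+w_k)\big\}.
\end{equation}
\end{thm}

The function $\Phi$ is the ground state energy of a system of constrained spherical replicas. For even $\nu$ and positive definite $Q$ it is given by a Parisi-type formula, see Ko \cite{Ko} and Auffinger and Zhou \cite{AZ}.

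Two limitations should be mentioned. Our proof uses compactness and gives no bound on $L$. Also, when $\nu$ is not even we do not prove that $B_N$ converges. In that case \eqref{eq:finiteN} reduces the question to the convergence of $\Phi_N$, a non-convex problem of the kind studied recently in \cite{CHI,CM}.

\subsection{Conditioning and attaching}

The generalized TAP approach of Subag \cite{SubagTAP} rests on the following fact. Once the linear term of the Hamiltonian at a point $m$ is removed, a structure which has many orthogonal copies around $m$ can be found around every other point of the same norm as well. We use a version of this in which $m$ is replaced by a subspace of bounded dimension, to which new directions are \emph{attached}.

The proof of Theorem \ref{thm:short} has three steps. In Section \ref{sec:cond} we show that any event of probability $e^{-O(N)}$ becomes typical, up to a small uniform error, after conditioning on the gradient of $H$ along a subspace of bounded dimension and adding a shift supported there. It follows that the landscape around a pair of points has essentially finitely many shapes. So, up to a small loss, whatever can be done by a path of bounded length can be done with a uniform bound on the length (Lemma \ref{lem:uniform}).

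This alone does not suffice, since the small losses could add up over the many scales of an exponentially long path. In Section \ref{sec:attach} we measure by an entropy, the \emph{rank}, how freely a point can move relative to a subspace. We prove that if enlarging the subspace hardly lowers the rank, then two different enlargements can be linked through a common copy of the point (Proposition \ref{prop:hop}). The error in this operation is quadratic in the attached directions. By the Pythagorean theorem such errors do not accumulate, however many times the operation is nested. In Section \ref{sec:pf1} we conclude by an induction on the rank, which has a bounded number of steps.

\subsection{Earlier related works}

Barriers in the pure models have been studied in physics since the work of Kurchan, Parisi and Virasoro \cite{KPV}. Cavagna, Giardina and Parisi \cite{CGP} estimated them with finitely many replicas, Ros, Biroli and Cammarota \cite{RBC} counted the saddles near a deep state, and Rizzo \cite{Rizzo} studied activated trajectories of bounded duration. Theorem \ref{thm:short} shows that, for the energy barrier, nothing is lost by considering only chains of finitely many replicas.

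On the rigorous side, the mean number of critical points was computed by Auffinger, Ben Arous and \v{C}ern\'y \cite{ABC}, and Subag \cite{SubagGibbs} showed that the components near the ground state energy are small in the pure models. Lower bounds on free energy barriers, obtained from two replicas, lead to the slow mixing results of Gheissari and Jagannath \cite{GJ} and Ben Arous and Jagannath \cite{BAJ}. In the other direction, the construction of \cite{SubagFollow} reaches the ground state by small orthogonal steps in full replica symmetry breaking models. We are not aware of an earlier proof that the barrier converges in a model where it is extensive.

Several ideas are borrowed from elsewhere. Proposition \ref{prop:cond} is in the spirit of the theorems of Friedgut and Bourgain on coarse thresholds \cite{Friedgut}, and of Eldan's decomposition of measures with low gradient complexity \cite{Eldan}. Its proof uses Hermite expansions as in Chatterjee's work on chaos \cite{Chatterjee}. The rank, and the amalgamation which it permits, are modeled on the theory of sparse random graphs of Shelah and Spencer \cite{SS} and on independence theorems in model theory \cite{Hrushovski}. The existence of $\Phi$ is the argument of Guerra and Toninelli \cite{GT}. The Gaussian inequalities which we use can all be found in \cite{BGL}.

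\section{Conditioning on finitely many gradients}\label{sec:cond}

Let $\cE=\bigoplus_{k:\gamma_k\neq0}\mathrm{Sym}^k(\R^N)$, with the Euclidean norm $|\cdot|$, and put $\bt(x)=(\gamma_kx^{\otimes k})_k$. We identify $h\in\cE$ with the polynomial $h(x)=\langle h,\bt(x)\rangle$. Then $H$ is a centered Gaussian vector in $\cE$ with covariance $I/N$. Define
\[
\|h\|:=\max_{|x|\leq1}|h(x)|\leq|h|,
\]
and let $A^\eta$ be the $\eta$-neighborhood of $A\subset\cE$ in this norm. Constants $C$ depend only on $\nu$.

The derivatives of $h$ on the ball of radius $2$ are bounded by $C\|h\|$, so $\|h\|$ is comparable to a maximum over a net of $e^{CN}$ points. In particular $\E\|H\|\leq C$. We fix $\Lambda$ such that the event $\Omega$ that $|H|,|\nabla H|\leq\Lambda$ on the unit ball has probability tending to one.

Using a net of orthonormal frames, we also have the following union bound. For any $m$ and $\eta$ there is $C_0$ such that, if $A$ is invariant under the rotations which fix $e_1,\ldots,e_m$, then
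\begin{equation}\label{eq:union}
\P\big(\Omega\cap\{H\circ O\in A\text{ for some }O\in O(N)\}\big)\leq e^{C_0N}\P(H\in A^\eta).
\end{equation}

For a subspace $U\subset\R^N$, let $P_U$ be the orthogonal projection onto $U$. Let $\Pi_U$ be the orthogonal projection of $\cE$ onto the tensors with at most one leg in $U^\perp$. Knowing $\Pi_Uh$ is the same as knowing $\nabla h$ on $U$. We write $P_U^\perp=I-P_U$ and $\Pi_U^\perp=I-\Pi_U$.

\begin{prop}\label{prop:cond}
For any $C_0,\eta>0$ there is $r$ such that the following holds for large $N$. If $\P(H\in A)\geq e^{-C_0N}$, then there are a subspace $U\ni e_1,e_2$ with $\dim U\leq r$ and a tensor $a=\Pi_Ua$ with $|a|\leq r$, such that
\[
\P\big(a+\Pi_U^\perp H\in A^\eta\big)\geq3/4.
\]
\end{prop}

The proposition is proved in Section \ref{subsec:cond}, using two lemmas. Call $f:\cE\to\R$ \emph{regular} if it is smooth, $\|\nabla^2f\|_{\op}\leq K$, and $f$ is $\beta$-Lipschitz for $\|\cdot\|$. Constants $C_1$ may depend on $\nu,\beta,K$.

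The gradient $S$ of a regular function lies in $\beta\,\mathrm{conv}\{\pm\bt(x):|x|\leq1\}$. We view elements of $\cE$ as matrices, with rows indexed by the first leg. Then $S$ has nuclear norm at most $\beta$. Let $V_\lambda=V_\lambda(S)\subset\R^N$ be the span of its left singular vectors with singular value larger than $\lambda$, so that $\dim V_\lambda\leq\beta/\lambda$.

If $\xi$ is a centered Gaussian vector with covariance $tI/N$, then for any fixed $h$,
\begin{equation}\label{eq:stable}
\Var\nabla f(h+\xi)\leq C_1\sqrt t.
\end{equation}
Indeed, $S=\nabla f(h+\xi)$ satisfies $|S-\E S|^2\leq2\beta\|S-\E S\|$. Each variable $\langle S-\E S,\bt(x)\rangle$ is subgaussian with variance proxy $K^2t/N$, and we take the maximum over a net.

\begin{lem}\label{lem:smooth}
Let $f$ be regular and $t\in(0,1]$. Let $B_s$ be a Brownian motion in $\cE$ with covariance $sI/N$, independent of a random vector $X$. Put $f_s(h)=\E f(h+B_{t-s})$. There is $s\in(0,t)$ such that $S=\nabla f_s(X+B_s)$ and $G=\nabla^2f_s(X+B_s)$ satisfy
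\begin{equation}\label{eq:tail}
\E\big\|G\,\Pi_{V_\lambda}^\perp\big\|_{\HS}^2\leq C_1N\lambda^{1/6}/t\qquad\text{for all }\lambda\in(0,1].
\end{equation}
\end{lem}

The second lemma concerns the following exploration. We are given finitely many independent centered Gaussian vectors in $\cE$ with scalar covariances, and a subspace $U$. Their projections by $\Pi_U$ have been revealed. A \emph{query} adds to $U$ a vector which depends on the revealed information, and reveals the projections for the new $U$. Denote the revealed information by $\cG$. Conditionally on $\cG$, the projections by $\Pi_U^\perp$ have their original Gaussian law.

\begin{lem}\label{lem:query}
Let $Y$ be the sum of a revealed vector and some of the Gaussian vectors above, with total covariance at most $I/N$. Let $f$ be regular, and suppose that $S=\nabla f(Y)$ and $G=\nabla^2f(Y)$ satisfy \eqref{eq:tail}. For any $\eta>0$, a number of queries depending only on $\nu,\beta,K,t,\eta$ produces a $\cG$-measurable tensor $\hat S$ with all legs in $U$, such that $|\hat S|\leq\beta$ and $\E|S-\hat S|^2\leq\eta$. Here $N$ is large in terms of these parameters and a bound on the initial dimension of $U$.
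\end{lem}

\subsection{Proof of Lemma \ref{lem:smooth}}

Write $S_s$ and $G_s$ for the gradient and Hessian of $f_s$ at $X+B_s$. Then $S_s$ is a martingale and $dS_s=G_s\,dB_s$. For a matrix $S$, define the convex function
\[
\psi_\mu(S):=\max_{\|T\|_{\op}\leq2\mu}\big\{\langle T,S\rangle-\tfrac12|T|^2\big\}.
\]
The maximizer $T_0=\nabla\psi_\mu(S)$ is obtained by truncating the singular values of $S$ at $2\mu$, and $0\leq\psi_\mu(S_s)\leq2\mu\beta$. Let $P_\mu$ and $Q_\mu$ project onto the left and right singular vectors of $S$ with singular value larger than $\mu$. If $|D|\leq\mu$, then $T=T_0+P_\mu^\perp DQ_\mu^\perp$ is admissible, and gives
\[
\psi_\mu(S+D)\geq\psi_\mu(S)+\langle T_0,D\rangle+\tfrac12|P_\mu^\perp DQ_\mu^\perp|^2.
\]
For larger $D$ the same holds without the last term. By Fatou's lemma, the lower right derivative of the non-decreasing function $\E\psi_\mu(S_s)$ is therefore at least
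\[
\frac1{2N}\E\sum_z|P_\mu^\perp(G_sz)Q_\mu^\perp|^2,
\]
where $z$ runs over an orthonormal basis of $\cE$. The sum of $\mu^{-1/2}\E\psi_\mu(S_s)$ over dyadic $\mu\leq1$ is at most $C\beta$. Hence there is $s$ such that for all these $\mu$,
\begin{equation}\label{eq:tailblock}
\E\sum_z|P_\mu^\perp(Gz)Q_\mu^\perp|^2\leq C_1N\sqrt\mu/t.
\end{equation}

Let $\lambda\leq\mu$. Let $P'$ apply $P_\lambda^\perp$ to the second leg, so that it acts on matrices from the right. For a symmetric tensor $D$,
\[
|\Pi_{V_\lambda}^\perp D|^2\leq C|P_\lambda^\perp DP'|^2\leq2C|P_\mu^\perp DQ_\mu^\perp|^2+2C|DQ_\mu P'|^2.
\]
By the symmetry of $S$, $|Q_\mu P'|^2\leq|SP'|^2/\mu^2=|P_\lambda^\perp S|^2/\mu^2\leq\beta\lambda/\mu^2$. Therefore $\sum_z|(Gz)Q_\mu P'|^2\leq K^2N\beta\lambda/\mu^2$. Take $D=Gz$ and $\mu$ of order $\lambda^{1/3}$, and use \eqref{eq:tailblock}. This bounds $\E\|\Pi_{V_\lambda}^\perp G\|_{\HS}^2$ by the right-hand side of \eqref{eq:tail}. Since the Hessian $G$ is a symmetric operator, \eqref{eq:tail} follows.\qed

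\subsection{Proof of Lemma \ref{lem:query}}

Write $P=P_U$, $\Pi=\Pi_U$ and $R=P^\perp SS^{T}P^\perp$. At each step, query a top eigenvector of $\E[R\,|\,\cG]$. This increases $\E\tr(PSS^T)\leq\beta^2$ by $\E\|\E[R\,|\,\cG]\|_{\op}$. So among the first $k$ steps there is one at which
\begin{equation}\label{eq:w0}
\E\big|\E[R\,|\,\cG]\big|^2\leq\beta^4/k.
\end{equation}
We stop at this step, and claim that $\E|R|^2\to0$ as $k,N\to\infty$, uniformly in the remaining data.

Given $\cG$, we have $Y=a+\sigma\Pi^\perp Z/\sqrt N$ with $Z$ standard Gaussian and $\sigma\leq1$. For a function $F$ of $(\cG,Z)$ with values in a Hilbert space, let $w_d(F)$ be the mean square of its Hermite component of degree $d$ in $Z$. Let $Z'$ be a $\rho$-correlated copy of $Z$, and mark functions of $Z'$ by primes. Then
\[
\E\langle F,F'\rangle=\sum_d\rho^dw_d(F),\qquad d\,w_d(F)=w_{d-1}(\nabla_ZF).
\]
The derivative of $R$ in direction $z$ is $\sigma(T(z)+T(z)^T)$, where
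\[
T(z):=N^{-1/2}P^\perp(G\Pi^\perp z)S^TP^\perp.
\]
Hence $d\,w_d(R)\leq4w_{d-1}(T)$. Since $\|T\|_{\HS}^2\leq K^2\beta^2$, we get $\sum_dd\,w_d(R)\leq4K^2\beta^2$.

Fix $\lambda$ and let $V=V_\lambda(S)$. Write $T=T_1+T_2$ by splitting $G=G\Pi_V+G\Pi_V^\perp$. By \eqref{eq:tail}, $\E\|T_2\|_{\HS}^2\leq C_1\lambda^{1/6}/t$. Put $\Theta=S^TP^\perp S'$, and note that $|\Theta|^2=\langle R,R'\rangle$. Denoting the nuclear norm by $\|\cdot\|_1$, we have
\[
|\langle T_1,T_1'\rangle|\leq N^{-1}K^2|\Theta|\,\big\|\Pi_V\Pi^\perp\Pi_{V'}\big\|_1.
\]

To bound the last factor, expand each of the three projections as a sum of tensor products over the legs. In each term, at most one leg is outside $V$, at most one is outside $V'$, and at least two carry $P^\perp$. A term has nuclear norm bounded in terms of $\beta/\lambda$, unless the same leg is outside both $V$ and $V'$. In that case this leg contributes at most $N$, and another leg carries the factor $P_VP^\perp P_{V'}$, whose operator norm is at most $|\Theta|/\lambda^2$. Hence $\|\Pi_V\Pi^\perp\Pi_{V'}\|_1\leq C_\lambda(N|\Theta|+1)$, and
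\begin{equation}\label{eq:degree}
\sum_d\rho^dw_d(T_1)\leq C_\lambda\sum_d\rho^dw_d(R)+C_\lambda/N,
\end{equation}
where $C_\lambda$ does not depend on $U$.

Now let $k,N\to\infty$. By \eqref{eq:w0}, $w_0(R)\to0$. Suppose that $w_j(R)\to0$ for all $j<d$. Then \eqref{eq:degree} gives $\limsup w_{d-1}(T_1)\leq C_\lambda\beta^4\rho$ for every $\rho\in(0,1)$, so $w_{d-1}(T_1)\to0$. Thus $\limsup w_d(R)\leq C_1\lambda^{1/6}/t$ for every $\lambda$, so $w_d(R)\to0$. Since $\sum_dd\,w_d(R)$ is bounded, the claim follows.

Let $\tilde S$ be obtained from $S$ by projecting all legs onto $U$. Then
\[
|S-\tilde S|^2\leq p|P^\perp S|^2\leq p\beta|R|^{1/2}.
\]
Given $\cG$, the tensor $\tilde S$ is a $K$-Lipschitz function of $Y$ with values in a space of bounded dimension. By the Poincar\'e inequality, its conditional variance is $O(1/N)$. We take $\hat S=\E[\tilde S\,|\,\cG]$.\qed

\subsection{\label{subsec:cond}Proof of Proposition \ref{prop:cond}}

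We may assume that $\eta\leq1$. Let $d(h)$ be the minimum of $1$ and the distance from $h$ to $A$ in $\|\cdot\|$, and put $\beta=2(C_0+3)/\eta$. Apply to $\beta d$ the Lasry--Lions regularization \cite{LL} with respect to $|\cdot|$, and mollify. These operations are monotone and commute with translations and with adding constants, so they preserve the Lipschitz constant for $\|\cdot\|$. We obtain a regular $f$ with $|f-\beta d|\leq1$ and $K=K(\beta)$.

Let $\mu$ be the law of $H$ tilted by $e^{-Nf}$. The normalizing constant is at least $e^{-(C_0+1)N}$. Hence $\mu(A^{\eta/2})\geq1-e^{-N}$. By Gaussian concentration, $\|h\|\leq C_1$ with $\mu$-probability tending to one.

Consider the stationary diffusion, reversible for $\mu$,
\[
dX_u=-\big(X_u+\nabla f(X_u)\big)du+\sqrt2\,dB_u.
\]
For $u\leq1$, $X_u$ is within Euclidean distance $\beta u$ of $e^{-u}X_0$ plus an independent Gaussian vector with covariance at most $2uI/N$. By reversibility and \eqref{eq:stable},
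\begin{equation}\label{eq:modulus}
\E|\nabla f(X_{2u})-\nabla f(X_0)|^2=2\E\Var\big(\nabla f(X_u)\,\big|\,X_0\big)\leq C_1\sqrt u.
\end{equation}

Fix a large time $T$, and then a small step $t=T/n$. Let $\xi_i=\sqrt2\int_{(i-1)t}^{it}e^{u-it}dB_u$. Set $\hat X_0=X_0$, $\hat S_0=0$ and
\[
\hat X_i=e^{-t}\hat X_{i-1}-(1-e^{-t})\hat S_{i-1}+\xi_i.
\]
We define $\hat S_i$ by an exploration which starts with $U=\mathrm{span}(e_1,e_2)$ and with $X_0$ revealed. At step $i$, use Lemma \ref{lem:smooth} to split $\xi_i$ into two independent Gaussian parts. Add both to the exploration, and apply Lemma \ref{lem:query} to the smoothed function. Together with \eqref{eq:stable}, this gives after a bounded number of queries a revealed tensor $\hat S_i$, with all legs in $U$, such that $\E|\hat S_i-\nabla f(\hat X_i)|^2\leq C_1\sqrt t$.

By \eqref{eq:modulus}, the errors $\epsilon_i=(\E|X_{it}-\hat X_i|^2)^{1/2}$ satisfy $\epsilon_1\leq\beta t$ and $\epsilon_{i+1}\leq(1+Kt)\epsilon_i+C_1t^{5/4}$. So $\epsilon_n\leq C_1e^{KT}t^{1/4}$.

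Finally, add to the exploration an independent copy $H'$ of $H$, and put $J=e^{-T}H'+\sum_ie^{it-T}\xi_i$. Then $J$ has the law of $H$, and
\[
\hat X_n=J-D+e^{-T}(X_0-H'),
\]
where $D$ is revealed, has all legs in $U$, and satisfies $|D|\leq\beta$. Put $a=\Pi_UJ-D$. Note that $|\Pi_UJ|\leq C'\|J\|$, where $C'$ depends only on $\nu$ and the bound on $\dim U$.

Since $X_T$ has law $\mu$, for large $T$ and small $t$ there is $r$ such that, with probability at least $3/4$, $|a|\leq r$ and $a+\Pi_U^\perp J\in A^\eta$. The same is then true conditionally on some value of $\cG$. Given $\cG$, $a$ and $U$ are fixed and $\Pi_U^\perp J$ has the law of $\Pi_U^\perp H$.\qed

\section{Copies and attachments}\label{sec:attach}

In this section and the next we fix small $\epsilon,\delta>0$ and a non-principal ultrafilter $\cU$ on $\mathbb N$. Limits in $N$ are taken along $\cU$, and `w.h.p.' means with probability tending to one along $\cU$. All isometries are linear.

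\subsection{Paths which survive copying}

For a subspace $V\subset\R^N$ and an isometry $\phi:V\to\R^N$, define the defect
\[
\df\phi:=\max_{v\in V,\,|v|\leq1}\big\{H(v)-\epsilon|v|^2-H(\phi v)\big\}\geq0.
\]
For unit vectors $x,y$ and $m\geq4$, define
\[
W_m(x,y):=\sup_{V\ni x,y,\ \dim V\leq m}\ \inf_\phi\big\{M_m(\phi x,\phi y)+\df\phi\big\}.
\]
So $W_m(x,y)$ is large if $x$ and $y$ are joined by a short high path in every good copy of some subspace which contains them. The function $W_m$ increases with $m$, is at most $M_m$, and is $3$-Lipschitz in $H$ for $\|\cdot\|$. By adding subspaces and concatenating paths, we have on $\Omega$, for $|y-y'|\leq1$,
\begin{align}
W_{m+m'}(x,z)&\geq\min\{W_m(x,y),W_{m'}(y,z)\},\label{eq:W1}\\
W_4(y,y')&\geq H(y)-\epsilon-\Lambda|y-y'|,\label{eq:W2}\\
W_{m+2}(x,y')&\geq W_m(x,y)-\Lambda|y-y'|.\label{eq:W3}
\end{align}

\begin{lem}\label{lem:uniform}
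For any $\eta>0$ there is $m_0$ such that for every $m$, w.h.p.\ $W_m(x,y)\leq W_{m_0}(x,y)+2\eta$ for all $x,y$.
\end{lem}

\begin{proof}
Otherwise there are $m_1<m_2<\cdots$, with gaps at least $4$, such that for each $n$, with probability bounded from below, some pair has $W_{m_{n+1}-2}-W_{m_n+2}>2\eta$. By \eqref{eq:W3} we may move the pair so that its overlap lies in a fixed finite set, and then $W_{m_{n+1}}-W_{m_n}\geq3\eta/2$. Hence there are an overlap $\rho$ and a level $c$ such that, for infinitely many $n$, with probability bounded from below, some pair with overlap $\rho$ satisfies
\[
W_{m_n}\leq c,\qquad W_{m_{n+1}}\geq c+\eta.
\]

Let $A_n\subset\cE$ be the set on which this holds for a fixed pair in $\mathrm{span}(e_1,e_2)$. These sets are invariant under the rotations which fix $e_1,e_2$, and their mutual distances in $\|\cdot\|$ are at least $\eta/3$. Put $\eta'=\eta/20$. By \eqref{eq:union}, $\P(H\in A_n^{\eta'})\geq e^{-C_0N}$ with $C_0$ independent of $n$.

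Apply Proposition \ref{prop:cond} to these sets, with precision $\eta'$, to obtain pairs $(U_n,a_n)$. All the legs of $a_n$ lie in a subspace of bounded dimension. After a rotation, this subspace and $U_n$ are spanned by initial coordinate vectors, and $a_n$ lies in a fixed bounded subset of a space of bounded dimension. So among sufficiently many indices there are two with $U_n=U_{n'}$ and $|a_n-a_{n'}|\leq\eta'$. With probability at least $1/2$, the events in Proposition \ref{prop:cond} hold for both. Then $A_n$ and $A_{n'}$ are at distance at most $5\eta'$, a contradiction.
\end{proof}

\subsection{Profiles}

Let $C$ and $D$ be Euclidean spaces of fixed finite dimension. A \emph{profile} on $(C,D)$ is a polynomial $g(c+d)$ on $C\oplus D$, of degree at most $p$, all of whose terms have degree at least two in $d$. We measure profiles by their maximum on the unit ball, and inequalities between them are understood on this ball. The profile of a map $\iota:C\oplus D\to\R^N$ is
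\[
H^\iota(c+d):=H(\iota c+\iota d)-H(\iota c)-\nabla H(\iota c)\cdot\iota d.
\]
By Taylor's formula, for maps of norm at most $2$ and on $\Omega$,
\begin{equation}\label{eq:perturb}
|H^\iota-H^{\iota'}|(c+d)\leq C_2\|\iota-\iota'\|_{\op}|d|^2,
\end{equation}
where $C_2$ does not depend on the dimensions.

An \emph{attachment} to an isometry $\iota_0:C\to\R^N$ is an isometric extension $\iota$ of it to $C\oplus D$. Let $\zeta$ be an independent Gaussian vector in $\R^N$ with covariance $I/N$. For a set of profiles $\cT$, a unit vector $y\in C\oplus D$ and a subspace $F\subset\R^N$, define
\[
\CAP_\tau(H,\iota_0,F):=\sup\frac1NI(\iota y\,;\,\iota y+\delta\zeta).
\]
Here $I$ is the mutual information, and the supremum is over all laws of a random attachment $\iota$ such that $\iota D\perp F$ and $H^\iota$ is within $\tau$ of $\cT$. The supremum is $-\infty$ if there is no such attachment. Otherwise it lies in $[0,\bar c]$, where $\bar c:=\frac12\log(1+\delta^{-2})$. For a fixed $\iota_0$, put
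\[
\capa(\cT,y):=\sup\Big\{s:\ \lim_N\P\big(\CAP_\tau(H,\iota_0,\{0\})\geq s\big)>0\text{ for all }\tau>0\Big\}.
\]
We say that $g$ is \emph{attachable} if $\capa(\{g\},y)\geq0$. This does not depend on $y$, and attachable profiles form a closed set.

We will use that, for random vectors $Y,Y'$ in the unit ball,
\begin{equation}\label{eq:PW}
|I(Y;Y+\delta\zeta)-I(Y';Y'+\delta\zeta)|\leq C_\delta N(\E|Y-Y'|^2)^{1/2}.
\end{equation}
This follows from the bound $N\delta^{-2}(1+|z|)$ on the gradient of the log-density of $Y+\delta\zeta$ at $z$, see \cite{PW}. In particular, modifying a random attachment by $o(1)$ in probability does not affect the limits above.

\begin{lem}\label{lem:every}
Let $s<\capa(\cT,y)$, $\tau>0$ and $m\geq1$. Then w.h.p.\ $\CAP_\tau(H,\iota_0,F)\geq s$ for all isometries $\iota_0$ and all $F$ with $\dim F\leq m$.
\end{lem}

\begin{proof}
The profile $H^\iota$ is Lipschitz in $H$, uniformly in $\iota$. By Gaussian concentration, we may therefore replace positive probability by high probability in the definition of $\capa$. An attachment is $o(1)$-orthogonal to an independent uniform subspace of bounded dimension in $(\iota_0C)^\perp$. By rotation invariance and \eqref{eq:PW}, for any fixed $\iota_0$ and any fixed $F'$ of bounded dimension,
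\begin{equation}\label{eq:fixedF}
\CAP_{\tau/4}(H,\iota_0,F')\geq s\quad\text{w.h.p.}
\end{equation}

Suppose that the lemma fails. By \eqref{eq:union}, for some fixed $\iota_0$ and $F$, the set $A=\{h:\CAP_{\tau/2}(h,\iota_0,F)<s\}$ has probability at least $e^{-C_0N}$. Apply Proposition \ref{prop:cond} with $\eta$ small compared to $\tau$, and let $h=a+\Pi_U^\perp H$. If $\iota D\perp U$, then $h^\iota=H^\iota$, since a profile involves only components with two legs in $\iota D$. By \eqref{eq:fixedF} with $F'=F+U$, w.h.p.\ $\CAP_{\tau/4}(h,\iota_0,F)\geq s$. Then $h\notin A^\eta$, a contradiction.
\end{proof}

The next lemma is the uniform concentration of \cite{SubagTAP}, in the present setting.

\begin{lem}\label{lem:few}
If $g$ is not attachable, there are $\tau>0$ and $k$ such that w.h.p.\ no $\iota_0$ has $k$ attachments with mutually orthogonal spaces $\iota_iD$ and with $\|H^{\iota_i}-g\|\leq\tau$ for all $i$.
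\end{lem}

\begin{proof}
Choose $\tau$ such that w.h.p.\ a fixed $\iota_0$ has no attachment with profile within $3\tau$ of $g$. Let $X$ be the minimum of $k^{-1}\sum_i\|H^{\iota_i}-g\|$ over families of $k$ orthogonal attachments to $\iota_0$. Their profiles depend on orthogonal components of $H$, so $X$ is $O(k^{-1/2})$-Lipschitz for $|\cdot|$. Since $X\geq3\tau$ w.h.p., we have $\P(X\leq2\tau)\leq e^{-ck\tau^2N}$. Take $k$ large and use \eqref{eq:union}.
\end{proof}

\subsection{Attaching a common point}

For a profile $g$ on $(C,D)$, define
\[
v(g,y):=\capa\big(\{k:\ k\geq g-\tfrac\epsilon2|d|^2\},\,y\big).
\]
This quantity can only decrease when $C$ and $D$ are enlarged and $g$ is extended to the larger space.

Now let $C=C_0\oplus C_1$. Let $g_1$ be an attachable profile on $(C_0,C_1)$, and let $g_2$ be an attachable profile on $(C,D)$. Then $g=g_1+g_2$ is a profile on $(C_0,C_1\oplus D)$. Let $C_1'$ be a second copy of $C_1$, and put $C^+=C_0\oplus C_1\oplus C_1'$.

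\begin{prop}\label{prop:hop}
There is $\kappa>0$, depending only on $\nu,\epsilon,\delta$, such that the following holds whenever $v(g,y)<v(g_2,y)+\kappa$. For any $\tau>0$ there are an attachable profile $k$ on $(C^+,D^+)$, for some space $D^+$, and isometries $i_1,i_2:C\oplus D\to C^+\oplus D^+$ with these properties. Both are the identity on $C_0$ and map $D$ into $D^+$. They map $C_1$ identically onto $C_1$ and $C_1'$, respectively. Moreover,
\begin{equation}\label{eq:hop}
k\circ i_\ell\geq g_2-\epsilon|d|^2-\tau\quad(\ell=1,2),\qquad|i_1y-i_2y|\leq3\delta.
\end{equation}
\end{prop}

\begin{proof}
Fix $\alpha\in(0,1)$ with $2C_2\sqrt\alpha\leq\epsilon/2$. Let $\kappa'$ be small in terms of $\epsilon$ and $\delta$, and put $\kappa=\alpha\kappa'$. Fix $s<v(g_2,y)$, $\tau>0$ and an isometry $\iota_0$ of $C_0$.

Let $\Gamma_0,\Gamma_1:C_1\to(\iota_0C_0)^\perp$ be random matrices with i.i.d.\ $\mathcal N(0,1/N)$ entries, independent of each other and of $H$. Put
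\[
\Gamma=\sqrt{1-\alpha}\,\Gamma_0+\sqrt\alpha\,\Gamma_1.
\]
These matrices are $o(1)$-close to isometries. Let $\bar\Gamma$ be the polar part of $\Gamma$. Let $F$ be the span of the vectors
\[
\nabla H(\iota_0c_0+\bar\Gamma c_1),\qquad\E\big[\nabla H(\iota_0c_0+\sqrt{1-\alpha}\,\Gamma_0c_1)\,\big|\,H,\Gamma\big],\qquad c_0+c_1\in C.
\]
It has bounded dimension. By Lemma \ref{lem:every}, w.h.p.\ we can choose, with a law depending only on $(H,\Gamma)$, a random attachment $\iota$ to $\iota_0\oplus\bar\Gamma$ such that
\begin{equation}\label{eq:iota}
\iota D\perp F,\qquad H^\iota\geq g_2-\tfrac\epsilon2|d|^2-\tau,
\end{equation}
and such that $Y=\iota y$ and $z=Y+\delta\zeta$ satisfy $I(Y;z\,|\,H,\Gamma)\geq sN-o(N)$. On the exceptional event, choose $\iota$ arbitrarily. Put $\mathcal I:=I(\Gamma;z\,|\,H)$.

\smallskip
\emph{Case 1: $\lim\mathcal I/N<\kappa'$.} We construct $k,i_1,i_2$. Let $(\Gamma',\iota')$ be a copy of $(\Gamma,\iota)$, conditionally independent given $(H,z)$. Then $|\iota y-\iota'y|\leq2\delta+o(1)$.

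The conditional law of $\Gamma'$ given $(H,z,\Gamma,\iota)$ has mean relative entropy $\mathcal I$ with respect to its Gaussian law. By Talagrand's transport inequality, there is a matrix $\tilde\Gamma$ with the law of $\Gamma$, independent of $(H,z,\Gamma,\iota)$, such that $\E|\tilde\Gamma-\Gamma'|^2\leq2\kappa'$. Symmetrically, there is $\hat\Gamma$ independent of $(H,z,\Gamma',\iota')$ with $\E|\hat\Gamma-\Gamma|^2\leq2\kappa'$.

With probability at least $1/2$, both distances are at most $\theta=\sqrt{10\kappa'}$. By independence, the range of $\tilde\Gamma$ is $o(1)$-orthogonal to the range of $\iota$, and the range of $\hat\Gamma$ is $o(1)$-orthogonal to the range of $\iota'$. So $\iota'D$ is orthogonal to the ranges of $\Gamma$ and $\tilde\Gamma$ up to an error $\theta+o(1)$ in operator norm.

Orthonormalize $(\iota_0,\Gamma,\tilde\Gamma)$. This gives an isometry of $C^+$ which is independent of $H$. After moving $\iota$ by $o(1)$ and $\iota'$ by $O(\theta)$ in operator norm, they agree with this isometry on the two copies of $C$, and they map $D$ orthogonally to its range. Choose an attachment of a space $D^+$ of dimension $2\dim D$ whose range contains both images of $D$. For small $\kappa'$, \eqref{eq:perturb} and \eqref{eq:iota} show that its profile and the induced maps $i_1,i_2$ satisfy \eqref{eq:hop}.

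These random triples lie in a compact set. Any triple in the support of their limiting law satisfies \eqref{eq:hop}, and its profile is attachable.

\smallskip
\emph{Case 2: $\lim\mathcal I/N\geq\kappa'$.} Relative entropy contracts under the Ornstein--Uhlenbeck semigroup, so $I(\Gamma_0;z\,|\,H)\leq(1-\alpha)\mathcal I$. By the chain rule,
\begin{equation}\label{eq:gain}
I(Y;z\,|\,H,\Gamma_0)=\mathcal I-I(\Gamma_0;z\,|\,H)+I(Y;z\,|\,H,\Gamma)\geq(s+\kappa)N-o(N).
\end{equation}

Given $(H,\Gamma,\iota)$, the matrix $\Gamma_0$ is $\sqrt{1-\alpha}\,\Gamma$ plus independent Gaussian noise. Two consequences follow. First, the map $(\iota_0,\Gamma_0,\Gamma_1,\iota|_D)$ on $C\oplus C_1'\oplus D$ is $o(1)$-close to an isometry. We regard it as a random attachment of $C_1'\oplus D$ to the orthonormalization of $(\iota_0,\Gamma_0)$, which is independent of $H$. Second, since $\iota D\perp F$, the Poincar\'e inequality gives
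\[
\nabla H(\iota_0c_0+\sqrt{1-\alpha}\,\Gamma_0c_1)\cdot\iota d=o(1).
\]
Let $j$ be the isometry which fixes $C_0$ and $D$, and maps $c_1$ to $\sqrt{1-\alpha}\,c_1+\sqrt\alpha\,c_1'$. The attachment maps $jy$ to $Y+o(1)$. By \eqref{eq:iota} and the last display, its profile $k$ satisfies w.h.p.
\begin{equation}\label{eq:target}
k(j(c+d))-k(jc)\geq g_2(c+d)-\tfrac\epsilon2|d|^2-2\tau.
\end{equation}

By \eqref{eq:gain} and \eqref{eq:PW}, the mean capacity of the attachments satisfying \eqref{eq:target}, with marked vector $jy$, is at least $s+\kappa-o(1)$. Capacities are bounded by $\bar c$. So if $\cT$ is the set of profiles satisfying \eqref{eq:target}, then $\capa(\cT,jy)\geq s+\kappa$.

We now transfer this to $g$. First attach $C_1$ to $\iota_0$ with profile within $\tau$ of $g_1$. By Lemma \ref{lem:every}, w.h.p.\ we can then attach $C_1'\oplus D$ with profile within $\tau$ of $\cT$ and with capacity at least $s+\kappa-\tau$. We may do so orthogonally to all the values of $\nabla H$ on the image of $C$.

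Composing with $j$ gives an attachment of $C_1\oplus D$ to $\iota_0$. Its restriction to $C$ is within $2\sqrt\alpha$ of the first attachment. By \eqref{eq:perturb} and \eqref{eq:target}, its profile is at least
\[
g_1-\tfrac\epsilon2|c_1|^2+g_2-\tfrac\epsilon2|d|^2-5\tau.
\]

\smallskip
Choose $s$ with $s+\kappa>v(g,y)$. If Case 2 occurred for arbitrarily small $\tau$, we would get $v(g,y)\geq s+\kappa$. So Case 1 occurs for all small $\tau$.
\end{proof}

\section{\label{sec:pf1}Proof of Theorem \ref{thm:short}}

The variable $X_L=\sup_{x,y}(M-M_L)(x,y)$ decreases with $L$ and is $2$-Lipschitz in $H$. By Gaussian concentration, if the theorem fails then there are $\epsilon_0>0$ and a sequence $N_L\to\infty$ with $\E X_L\geq\epsilon_0$ at $N=N_L$. Take an ultrafilter $\cU$ which contains this sequence.

Choose $\epsilon$ and $\delta\leq1/3$ with $\epsilon+3\Lambda\delta\leq\epsilon_0/4$. Let $\kappa$ be as in Proposition \ref{prop:hop}, and put $n=\lfloor\bar c/\kappa\rfloor+1$ and $\eta=\epsilon_0/(48n)$. Let $m_0$ be given by Lemma \ref{lem:uniform}.

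\subsection{The limiting landscape}

By a diagonal argument, we can fix one realization of $H$ for each $N$, such that each of countably many high probability events holds for $\cU$-almost all $N$. We include $\Omega$, the events $X_L>\epsilon_0/2$, and the conclusion of Lemma \ref{lem:uniform} for all $m$. In every pair of dimensions we also include the conclusion of Lemma \ref{lem:every} for a countable dense set of attachable profiles, all $m$ and all rational $\tau$. Lastly, we include the conclusion of Lemma \ref{lem:few} for countably many open balls which cover the non-attachable profiles.

For each $N$ we can then choose a level $E_N$ and unit vectors $x_0,\ldots,x_\omega$, with $|x_{t+1}-x_t|\leq\delta$ and $H(x_t)\geq E_N$, such that $E=\lim E_N$ satisfies
\begin{equation}\label{eq:contra}
\lim_NM_L(x_0,x_\omega)\leq E-\epsilon_0/2\qquad\text{for every }L.
\end{equation}
We have no bound on $\omega=\omega(N)$.

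Let $\cH$ be the Hilbert space of bounded sequences $x^{(N)}\in\R^N$, with inner product $\lim x^{(N)}\cdot y^{(N)}$, modulo null sequences. The functions $H$ and $\nabla H$ pass to $\cH$. An \emph{index} is a sequence $t(N)\in\{0,\ldots,\omega(N)\}$, and it defines a point $x_t\in\cH$ with $H(x_t)\geq E$. A set of indices is \emph{internal} if it is defined by a sequence of subsets of $\{0,\ldots,\omega(N)\}$. By a diagonal choice, if countably many internal sets cover an interval of indices, then finitely many of them do.

Put $W(x,y)=\sup_m\lim_NW_m(x,y)$. By \eqref{eq:W3}, this is well defined on $\cH$. By \eqref{eq:W1}, $W(x,z)\geq\min\{W(x,y),W(y,z)\}$. Isometries of finite-dimensional subspaces of $\cH$, and paths of finite length, lift to finite $N$. So $W(x,y)$ is the supremum of those $c$ for which some finite-dimensional $V\ni x,y$ has the following property:
\begin{equation}\label{eq:witness}
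\begin{gathered}
\text{for every isometry }\phi:V\to\cH\text{, some path of uniformly bounded length}\\
\text{joins }\phi x\text{ to }\phi y\text{ within }\{H\geq c-\df\phi\}.
\end{gathered}
\end{equation}

By Lemma \ref{lem:every}, in $\cH$ any attachable profile can be attached exactly to any isometry, orthogonally to any finite-dimensional subspace. We will always attach orthogonally to the values of $\nabla H$ on $\iota C$, so that
\begin{equation}\label{eq:additive}
H(\iota(c+d))=H(\iota c)+H^\iota(c+d).
\end{equation}

Call a closed separable subspace $\cM\subset\cH$ a \emph{core} if $\nabla H(\cM)\subset\cM$ and, for all finite-dimensional $C\subset\cM$ and $D\perp\cM$, the profile of $H$ on $(C,D)$ is attachable.

\begin{lem}\label{lem:core}
Every separable subspace of $\cH$ is contained in a core.
\end{lem}

\begin{proof}
Enlarge the subspace as follows. Add its image under $\nabla H$. For each $\iota_0$ in a countable dense set of isometries into it, and each of the countably many balls of profiles above, add the ranges of a maximal orthogonal family of attachments with profiles in that ball. These families are finite by Lemma \ref{lem:few}. Repeat countably many times, and let $\cM$ be the closure of the union. If the profile on $(C,D)$ were not attachable for some $C\subset\cM$ and $D\perp\cM$, then $D$ would extend one of the maximal families.
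\end{proof}

For a core $\cM$ and a unit vector $y$, define the \emph{rank}
\[
\rk(y\,|\,\cM):=\inf v(g,y)\in[0,\bar c].
\]
The infimum is over finite-dimensional $C\subset\cM$ and $D\perp\cM$ with $y\in C\oplus D$, and $g$ is the profile of $H$ on $(C,D)$.

\subsection{Induction on the rank}

Put $c_j=E-\epsilon-3\Lambda\delta-6j\eta$. We prove the following for $j=0,\ldots,n$.

\begin{quote}
$(*_j)$ If $a\leq b$ are indices, $\cP$ is a core, and $\rk(x_t\,|\,\cP)<j\kappa$ for all $t\in[a,b]$, then $W(x_a,x_b)\geq c_j$.
\end{quote}

Since $n\kappa>\bar c$, statement $(*_n)$ gives $W(x_0,x_\omega)\geq E-3\epsilon_0/8$. As $W_m\leq M_m$, this contradicts \eqref{eq:contra} and proves the theorem.

Statement $(*_0)$ is vacuous. Assume $(*_{j-1})$, write $c=c_{j-1}$, and let $a,b,\cP$ be as in $(*_j)$. We will cover $[a,b]$ by finitely many internal sets, on each of which $W\geq c_j$ for all pairs. The first of them is
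\[
O_b:=\{t:\ W_{m_0}(x_t,x_b)\geq c-3\eta\}.
\]
Fix $t\in[a,b]\setminus O_b$, and write $x=x_t$. Choose a core $\cM$ which contains $\cP$ and $x$.

\smallskip
\emph{Step 1: a point of high rank is linked to $x$.} For each $N$, let $u\in[t,b]$ be the first position with $W_{m_0}(x,x_u)<c-3\eta$. Suppose that $\rk(x_s\,|\,\cM)<(j-1)\kappa$ for all $s\in[t,u]$. Then $(*_{j-1})$ and Lemma \ref{lem:uniform} give $\lim W_{m_0}(x,x_u)\geq c-2\eta$, which is false.

So there is $y=x_s$, with $s\in[t,u]$, such that $\rk(y\,|\,\cM)\geq(j-1)\kappa$. By the choice of $u$, and by \eqref{eq:W2} if $s=u$, we have $W(x,y)\geq c-3\eta$. Let $V$ satisfy \eqref{eq:witness} for $x,y$ at level $c-4\eta$.

\smallskip
\emph{Step 2: copies of $x$ over $\cP$ are linked.} Choose a pair of spaces which shows that $\rk(y\,|\,\cP)<j\kappa$, and let $Z$ be their sum with $V$. Let $C_0$, $C_1$ and $D$ be the projections of $Z$ onto $\cP$, $\cM\ominus\cP$ and $\cM^\perp$. Then $x\in C:=C_0\oplus C_1$ and $V\subset C\oplus D$.

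Let $g_1$ and $g_2$ be the profiles of $H$ on $(C_0,C_1)$ and $(C,D)$. Since $\cP$ and $\cM$ are cores, both profiles are attachable, and
\begin{equation}\label{eq:decomp}
H(c_0+c_1+d)=H(c_0)+g_1(c_0+c_1)+g_2(c_0+c_1+d).
\end{equation}
The profile on $(C_0,C_1\oplus D)$ is $g=g_1+g_2$, and
\[
v(g,y)<j\kappa\leq v(g_2,y)+\kappa.
\]
Let $k,i_1,i_2$ be given by Proposition \ref{prop:hop} with $\tau=\eta$.

We claim that if two isometries $\phi,\phi':C\to\cH$ agree on $C_0$, then $\phi x$ and $\phi'x$ are joined by a path of uniformly bounded length within
\begin{equation}\label{eq:claim}
\big\{H\geq c-5\eta-\max(\df\phi,\df\phi')\big\}.
\end{equation}

Attach $g_1$ to $\phi|_{C_0}$, orthogonally to $\phi C+\phi'C$. This gives a third isometry $\chi$ of $C$. By \eqref{eq:additive} and \eqref{eq:decomp}, $\df\chi\leq\min(\df\phi,\df\phi')$. By symmetry, it is enough to join $\phi x$ to $\chi x$.

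Together, $\phi$ and $\chi$ define an isometry of $C^+$. Let $\iota$ be an attachment to it with profile $k$. Then $\tilde\phi=\iota i_1$ and $\tilde\chi=\iota i_2$ extend $\phi$ and $\chi$ to $C\oplus D$. For $w\in C$ and $d\in D$ with $|w+d|\leq1$, \eqref{eq:hop} and \eqref{eq:decomp} give
\begin{align*}
H(\tilde\phi(w+d))&\geq H(w)-\epsilon|w|^2-\df\phi+g_2(w+d)-\epsilon|d|^2-\eta\\
&=H(w+d)-\epsilon|w+d|^2-\df\phi-\eta.
\end{align*}
Thus $\df\tilde\phi\leq\df\phi+\eta$, and likewise for $\tilde\chi$. This is where the quadratic errors combine without accumulating.

By the choice of $V$, we can join $\phi x$ to $\tilde\phi y$, and $\chi x$ to $\tilde\chi y$, within the set \eqref{eq:claim}. The points $\tilde\phi y$ and $\tilde\chi y$ are at distance at most $3\delta$. On the geodesic between them, $H\geq E-\epsilon-\df\tilde\phi-3\Lambda\delta$, so it also lies in this set. The claim follows.

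\smallskip
\emph{Step 3: finitely many classes.} Put $\theta=\min(\eta,\delta)$. Let $O_x(\theta)$ be the set of unit vectors $z\in\cH$ for which there is an isometry $\psi:C\to\cH$ such that $\psi$ is the identity on $C_0$, $|\psi x-z|\leq\theta$, and $|H\circ\psi-H|\leq\theta$ on the unit ball of $C$.

Let $z,z'\in O_x(\theta)$, with isometries $\psi,\psi'$. For any isometry $\phi$ of $\psi C+\psi'C$, the maps $\phi\psi$ and $\phi\psi'$ agree on $C_0$ and have defect at most $\df\phi+\theta$. By Step 2, $W(\psi x,\psi'x)\geq c-6\eta$. Together with \eqref{eq:W2}, this gives
\[
W(z,z')\geq c-6\eta=c_j.
\]

The set $O_x(\theta)$ is determined by an orthonormal basis of $C_0$, the dimension of $C_1$, and the coordinates of $x$ and of $H|_C$ in an orthonormal basis of $C$. Since $C_0\subset\cP$ and $\cP$ is separable, these parameters range over a separable metric space. If the parameters of another point $x'$ are close enough to those of $x$, then $x'\in O_x(\theta/2)$. Hence countably many of the sets $O_x(\theta/2)$ contain all the points $x_t$ with $t\in[a,b]\setminus O_b$.

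Imposing the conditions which define $O_x$ at finite $N$, with tolerance $3\theta/4$, gives an internal set of indices. It contains those with $x_t\in O_x(\theta/2)$, and is contained in those with $x_t\in O_x(\theta)$. So finitely many such sets, together with $O_b$, cover $[a,b]$.

Start at $a$, jump to the last index in $[a,b]$ of a set which contains the current index, take one step along the chain, and repeat. We reach $b$ after finitely many moves. Each jump has $W\geq c_j$, and so does each step, by \eqref{eq:W2}. Hence $W(x_a,x_b)\geq c_j$, which proves $(*_j)$.\qed

\section{\label{sec:pf2}Proof of Theorem \ref{thm:barrier}}

Limits in $N$ are now ordinary limits. Put $\Delta_0=\Delta_k=\Delta$, and $\Delta_i=0$ for $0<i<k$. For a Gram matrix $Q$, define
\[
\Psi_N(Q):=\max\Big\{\min_i\big(H(x_i)-\Delta_i\big):\ (x_i\cdot x_j)_{i,j}=Q\Big\}.
\]

Joining consecutive points by geodesics shows that, on $\Omega$, $B_N\geq\Psi_N(Q)-\Lambda\delta$ for any $k$ and any $Q\in\mathcal Q_{k,\delta}$ with $\delta\leq1$. Conversely, by Theorem \ref{thm:short}, for any $\epsilon,\delta>0$ there is $k$ such that, with probability tending to one,
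\[
B_N\leq\sup_{Q\in\mathcal Q_{k,\delta}}\Psi_N(Q)+\epsilon.
\]
For fixed $k$, the functions $\Psi_N$ (on $\Omega$) and $\Phi_N$ are equicontinuous, since configurations with close Gram matrices can be rotated to be close. So \eqref{eq:finiteN} follows from the next lemma, applied on a finite net of matrices.

\begin{lem}\label{lem:minimax}
For fixed $Q$, in probability,
\[
\Psi_N(Q)-\min_w\Big\{\Phi_N(Q,w)-\sum_iw_i\Delta_i\Big\}\longrightarrow0.
\]
\end{lem}

\begin{proof}
The upper bound on $\Psi_N$ follows from Gaussian concentration, since a minimum is at most an average.

For the lower bound, fix a large $\beta$. Let $dx$ be the rotation invariant probability measure on configurations with Gram matrix $Q$, and define
\[
Z_w(H)=\int e^{\beta N\sum_iw_iH(x_i)}dx,\qquad F(w)=\frac1{\beta N}\E\log Z_w(H).
\]
By integrating over a ball of radius $1/\beta$ around a maximizer, we see that $F(w)\geq\Phi_N(Q,w)-O(\beta^{-1}\log\beta)$ on the simplex, uniformly in $N$. Let $w$ minimize $F(w)-\sum_iw_i\Delta_i$ on the simplex. Since $F$ is convex and $F(0)=0$, for every $i$,
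\begin{equation}\label{eq:KKT}
\partial_iF(w)-\Delta_i\geq\sum_\ell w_\ell\big(\partial_\ell F(w)-\Delta_\ell\big)\geq F(w)-\sum_\ell w_\ell\Delta_\ell.
\end{equation}

Sample $(x_i)$ from the corresponding Gibbs measure. Conditionally on the sample, $H$ has density proportional to
\[
\exp\Big(-\frac N2|h|^2+\beta N\sum_iw_ih(x_i)-\log Z_w(h)\Big).
\]
As $\log Z_w$ is convex, the Brascamp--Lieb inequality shows that $H(x_i)$ has conditional variance at most $1/N$. By rotation invariance its conditional mean does not depend on the sample, and so it equals $\partial_iF(w)$. By \eqref{eq:KKT}, with probability tending to one the sample satisfies
\[
H(x_i)-\Delta_i\geq F(w)-\sum_\ell w_\ell\Delta_\ell-o(1)
\]
for all $i$. Let $\beta\to\infty$.
\end{proof}

Now suppose that $\nu$ is even, and therefore convex on $[-1,1]$. Let $N=N_1+N_2$ with $N_1,N_2>k$, and put $\lambda=N_1/N$. If $(x_i^1)$ and $(x_i^2)$ have Gram matrix $Q$ in $\R^{N_1}$ and $\R^{N_2}$, then so do the vectors $x_i=(\sqrt\lambda\,x_i^1,\sqrt{1-\lambda}\,x_i^2)$. Compare the Gaussian processes
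\[
N\sum_iw_iH(x_i)\qquad\text{and}\qquad N_1\sum_iw_iH^1(x_i^1)+N_2\sum_iw_iH^2(x_i^2),
\]
where $H^1,H^2$ are independent Hamiltonians in dimensions $N_1,N_2$. They have equal variances. By the convexity of $\nu$, the first has smaller covariances. By Slepian's inequality, $N\Phi_N(Q,w)$ is superadditive, and so $\Phi_N$ converges to a limit $\Phi$. For fixed $k$ the convergence is uniform, by equicontinuity.

Let $B_\delta$ be the supremum over $k$ and $Q$ in \eqref{eq:limit}. It is monotone in $\delta$. The two bounds on $B_N$ at the beginning of this section and Lemma \ref{lem:minimax} show that for any $\epsilon>0$ and $\delta\leq1$, with probability tending to one,
\[
B_\delta-\Lambda\delta-\epsilon\leq B_N\leq B_\delta+\epsilon.
\]
This proves \eqref{eq:limit} in probability. Since $B_N$ is $1$-Lipschitz in $H$, Gaussian concentration and the Borel--Cantelli lemma give almost sure convergence.\qed

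\end{document}
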